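\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{defn*}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathsf E}
\newcommand{\V}{\mathsf V}
\newcommand{\Ht}{\mathsf H^2}
\newcommand{\SO}{\mathsf{SO}(2,1)}
\newcommand{\Det}{\mathsf{Det}}
\newcommand{\gap}{\mathsf{gap}}
\newcommand{\vn}{\mathbf n}
\newcommand{\va}{\mathbf a}
\newcommand{\vb}{\mathbf b}
\newcommand{\vd}{\mathbf d}
\newcommand{\ve}{\mathbf e}
\newcommand{\CP}{\mathcal C}
\newcommand{\N}{\mathcal N}
\newcommand{\T}{\mathcal T}
\newcommand{\G}{\mathscr G}

\begin{document}

\title[Crooked fundamental domains]{Crooked fundamental domains for Margulis spacetimes of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

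\begin{abstract}
A Margulis spacetime is the quotient of Minkowski $3$-space by a nonabelian free group of isometries acting properly. We prove that every Margulis spacetime has a fundamental polyhedron bounded by disjoint crooked planes. The group may contain parabolic elements and need not be finitely generated. When it is finitely generated, the spacetime decomposes into crooked ideal polygons, modeled on an ideal cell decomposition of the associated hyperbolic surface. This extends the theorem of Charette, Drumm and Goldman for the one-holed torus, and that of Danciger, Gu\'eritaud and Kassel for convex cocompact surfaces.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A \emph{Margulis spacetime} is the quotient $M=\E/\Gamma$ of Minkowski $3$-space by a nonabelian free group $\Gamma$ of isometries acting properly. The linear part of $\Gamma$ uniformizes a complete hyperbolic surface $\Sigma$. Our goal is to show that \emph{every Margulis spacetime has a fundamental polyhedron whose faces are disjoint crooked planes} (Theorem~\ref{thm:main}). We assume nothing about $\Sigma$. It may be nonorientable, it may have cusps, and it may have infinite topological type.

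Drumm~\cite{Dr} introduced crooked planes in order to construct proper actions, and Drumm and Goldman~\cite{DG1} conjectured that every Margulis spacetime arises from this construction. Charette, Drumm and Goldman proved the conjecture for the three-holed sphere~\cite{CDG1}, the two-holed cross-surface~\cite{CDG2} and the one-holed torus~\cite{CDG3}. In the last case they showed that $M$ is made of two crooked ideal triangles or one crooked ideal quadrilateral. Theorem~\ref{thm:finite} extends this description to all surfaces of finite type.

Danciger, Gu\'eritaud and Kassel~\cite{DGK2} proved the conjecture when $\Sigma$ is convex cocompact. They also announced a proof for finitely generated groups with parabolics. To our knowledge that proof has not appeared; compare \cite{Ch2}. For such groups, Choi, Drumm and Goldman~\cite{ChDG} proved topological tameness, and a preprint of Choi~\cite{Ch1} gives a decomposition by crooked planes which are allowed to meet. All of this work concerns finitely generated groups, and we know of no earlier result or announcement on the conjecture in infinite rank. The group must be torsion-free: Goldman and Laun~\cite{GL} give proper actions with torsion which have no crooked fundamental domain.

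Our proof uses neither the arc complex parametrization of \cite{DGK2} nor the properness criterion of \cite{GLM}. In finite rank we attach a convex cylinder in $\E$ to each end of $\Sigma$. A fixed point argument enlarges the cylinders and their translates until they meet face to face, and each rectangle of contact determines a crooked plane. In infinite rank we exhaust $\Gamma$ by finitely generated subgroups. The difficulty is that the limiting crooked planes might touch one another, or that their wings might accumulate. We prevent both by prescribing the shapes of the rectangles through a rule which depends on the packing itself.

Several ingredients come from earlier work. Strips and their waists are taken from \cite{DGK2}, and our disjointness lemma is a form of the criterion in \cite{DG2,BCDG}. The linking of two lines is the derivative of hyperbolic distance studied in \cite{DGK1}, and families of pairwise linked photons appear in \cite{Pa}. Invariant parabolic cylinders appear in \cite{ChDG}. Lemma~\ref{lem:identities} consists of infinitesimal versions of identities of Penner~\cite{Pe}, and its use to exclude crossings resembles the theory of expansive motions~\cite{RSS}.

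Section~\ref{sec:notation} fixes notation, and \S\ref{sec:affine} derives from properness the growth estimate on which the rest depends. Section~\ref{sec:finite} treats finitely generated groups. Section~\ref{sec:uniform} proves estimates which are uniform over an exhaustion of $\Gamma$. Section~\ref{sec:proper} passes to the limit and proves the main theorem.

\section{Notation and terminology}\label{sec:notation}

\subsection{Minkowski space and the hyperbolic plane}
Let $\E$ be Minkowski space, with origin $O$ and oriented vector space of translations $\V$. Write $u\cdot v$ for the inner product, of signature $(2,1)$, and define $u\times v$ by $(u\times v)\cdot w=\Det(u,v,w)$. We represent points of $\overline{\Ht}=\Ht\cup\partial\Ht$ by future-pointing vectors, of unit length for points of $\Ht$. The \emph{foot} of a point on a geodesic is its orthogonal projection.

For distinct $x,y\in\overline{\Ht}$, let $\vn(x,y)$ be the unit spacelike vector positively proportional to $x\times y$. It depends only on the oriented geodesic from $x$ to $y$, and it is equivariant under all of $\SO$.

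Given future null vectors $a,a'$ with $a\cdot a'=-1$, put $\ve=\vn(a,a')$ and
\[ \vd(s)=a'+s\ve+\tfrac12s^2a. \]
This identifies $\Ht$ with the upper halfplane, with $a$ at infinity. We call these \emph{coordinates at $a$}. Direct calculation gives
\begin{gather}
\vn_s:=\vn(a,\vd(s))=\ve+sa,\label{eq:ns}\\
\vn(\vd(s),\vd(t))=\vn_t+\frac{2\vd(t)}{s-t}=-\vn_s+\frac{2\vd(s)}{s-t},\label{eq:nst}\\
|z\cdot\vd(s)|=\frac{|z-s|^2}{2\operatorname{Im}z}\qquad(z\in\Ht).\label{eq:horo}
\end{gather}

\subsection{Linking of lines}
A \emph{photon} is a null line in $\E$. The \emph{linking} of two lines $L=X+\R x$ and $L'=Y+\R y$ with distinct directions $x,y\in\overline{\Ht}$ is
\[ \delta(L,L')=\vn(x,y)\cdot(Y-X). \]
It is symmetric, and it vanishes exactly when the lines meet. For photons $L_a,L_b$ with directions $a,b$ we write $\delta_{ab}$.

\begin{lemma}\label{lem:identities}
\begin{enumerate}
\item Suppose the geodesics $ac$ and $bd$ cross. Then a combination of $\delta_{ac},\delta_{bd}$ with positive coefficients equals a combination of $\delta_{ab},\delta_{bc},\delta_{cd},\delta_{da}$ with positive coefficients.
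\item Let $L_a,L_0,\dots,L_m$ be photons with directions $a,\vd(s_0),\dots,\vd(s_m)$, where $s_0<\dots<s_m$. Put $I_{jk}=(s_k-s_j)(\delta_{jk}-\delta_{aj}-\delta_{ak})$. Then $I_{0m}=\sum_j I_{j,j+1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a point $Y_x$ on each photon $L_x$. For (1), scale the vectors so that $a+c=b+d$, and give $a,c$ the sign $\epsilon=1$ and $b,d$ the sign $\epsilon=-1$. Then $\sum_{x,y}\epsilon_x\epsilon_y\Det(x,y,Y_y-Y_x)=0$. For (2), equation \eqref{eq:nst} gives $I_{jk}=2(\phi_j-\phi_k)$, where $\phi_j=\vd(s_j)\cdot(Y_j-Y_a)$.
\end{proof}

\subsection{Crooked planes and strips}
Let $\ell$ be a geodesic with endpoints $a,b$, and let $v\in\E$. The \emph{crooked plane} $\CP(\ell,v)$ is the union of the lines $v+\R x$, for $x\in\overline\ell$, and the two \emph{wings}
\[ v+\R a-\R_+\vn(a,b),\qquad v+\R b-\R_+\vn(b,a). \]
We call $\ell$ its \emph{geodesic} and $v$ its \emph{vertex}. The two orientations of $\V$ give the two kinds of crooked planes. Each wing is a union of parallel photons. Since $\vn(a,x)\cdot\vn(a,b)=1$,
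\begin{equation}\label{eq:wing}
\delta\big(v-\lambda\vn(a,b)+\R a,\;L'\big)=\delta(v+\R a,L')+\lambda.
\end{equation}

\begin{defn*}
A \emph{strip} is a transversely oriented geodesic together with future null vectors $\va,\vb$ representing its endpoints. Its \emph{waist} is the point of the geodesic in the direction of $\va+\vb$. Its \emph{vector} is $w=\pm(\va-\vb)$, with the sign for which
\begin{equation}\label{eq:cost}
\vn(x,y)\cdot w=|\vn(x,y)\cdot\va|+|\vn(x,y)\cdot\vb|
\end{equation}
whenever $x$ is weakly behind the geodesic and $y$ is weakly ahead of it.
\end{defn*}
\noindent
We call \eqref{eq:cost} the \emph{cost} of the strip along the geodesic $xy$. It vanishes only when $xy$ is the geodesic of the strip.

\begin{lemma}\label{lem:disjoint}
Let $\ell,\ell'$ be disjoint geodesics and suppose $v'-v=\int w\,d\nu$, where $\nu$ is a finite, compactly supported measure on the space of strips. Suppose that every strip in the support has $\ell$ weakly behind it and $\ell'$ weakly ahead, and that the support contains a strip along $\ell$ and a strip along $\ell'$. Then $\CP(\ell,v)$ and $\CP(\ell',v')$ are disjoint.
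\end{lemma}
\begin{proof}
Let $x\in\overline\ell$ and $y\in\overline{\ell'}$ be distinct. At least one of $\ell,\ell'$ differs from the geodesic $xy$, so $\vn(x,y)\cdot(v'-v)>0$ by \eqref{eq:cost}. By \eqref{eq:wing}, each line of direction $x$ in the first crooked plane has positive linking with each line of direction $y$ in the second. Hence they do not meet.

If $\ell$ and $\ell'$ share an endpoint $a$, then every strip in the support ends at $a$, and $a\cdot w$ is nonzero with constant sign. So the null planes $v+a^\perp$ and $v'+a^\perp$ are disjoint. They contain the photons of direction $a$ in the two crooked planes.
\end{proof}

\subsection{Crooked decompositions}\label{sec:decomp}
A crooked plane separates $\E$ into two \emph{crooked halfspaces}, corresponding to the two halfplanes bounded by its geodesic. A timelike ray whose direction lies in one of the open halfplanes eventually stays in the corresponding halfspace \cite{BCDG}. It follows that when two crooked planes are disjoint and have disjoint geodesics, their halfspaces are nested in the same way as their halfplanes.

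Consider a locally finite family of disjoint crooked planes with disjoint geodesics, invariant under a group $\Gamma$. Its complementary components and its members are the vertices and edges of a \emph{dual tree}. Say that a crooked plane \emph{cuts} $\gamma\in\Gamma$ if its geodesic bounds a halfplane $\mathfrak h$ with $\gamma\mathfrak h\subsetneq\mathfrak h$. Then $\gamma$ acts hyperbolically on the dual tree if and only if some member of the family cuts $\gamma$.

\begin{defn*}
Such a family is a \emph{crooked decomposition} if $\Gamma$ acts freely on its dual tree.
\end{defn*}
\noindent
Given a crooked decomposition, lift a maximal subtree of the quotient graph to the dual tree. The closures of the corresponding components form a fundamental polyhedron for $\Gamma$. Its faces are disjoint crooked planes, and its translates form a locally finite tiling of $\E$.

\section{Affine deformations}\label{sec:affine}

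From here until the proof of Theorem~\ref{thm:main}, $\Gamma$ is a nonabelian free group of isometries acting properly on $\E$. This section records the consequences of properness that we need.

\subsection{The Margulis invariant}
The linear part embeds $\Gamma$ as a discrete subgroup of $\SO$ \cite{FG,Ab}. In infinite rank this follows from the finitely generated case, because a nonelementary group of orientation-preserving isometries of $\Ht$ without elliptic elements is discrete \cite[\S8.3]{Be}. Thus $\Gamma$ acts on $\Ht$. Let $\Gamma^0$ be the subgroup preserving the orientation of $\Ht$. For a nonabelian subgroup $H\subset\Gamma$, let $\N(H)$ be the interior of the convex hull of its limit set.

The \emph{Margulis invariant} of $\gamma\in\Gamma^0\setminus\{1\}$ is $\alpha(\gamma)=\gamma^0\cdot(\gamma O-O)$. If $\gamma$ is hyperbolic, $\gamma^0=\vn(\gamma^-,\gamma^+)$, where $\gamma^-,\gamma^+$ are its repelling and attracting points. If $\gamma$ is parabolic, $\gamma^0$ is a fixed null vector with $\Det(x,\gamma x,\gamma^0)>0$ for timelike $x$. The \emph{Opposite Sign Lemma} says that for a free proper action these invariants are nonzero and all have the same sign. It is due to Margulis~\cite{Ma}, and to Charette and Drumm~\cite{CD} for parabolics. We orient $\V$ so that they are positive.

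\subsection{Growth of linking}
We write $\gamma\to\infty$ when $\gamma$ leaves every finite subset of $\Gamma$.

\begin{prop}\label{prop:growth}
For every compact $Q\subset\N(\Gamma)$,
\[ \inf_{x,x'\in Q}\ \vn(x,\gamma x')\cdot(\gamma O-O)\longrightarrow+\infty\qquad\text{as }\gamma\to\infty. \]
\end{prop}
\begin{proof}
Multiplying $\gamma$ on the right by a fixed element replaces $Q$ by a larger compact set and changes the expression by a bounded amount. So it suffices to consider sequences $\gamma_k\to\infty$ in $\Gamma^0$ and $x_k,x_k'\in Q$, and we may pass to subsequences.

Take future null vectors $e_\pm$ with $e_+\cdot e_-=-1$, and put $e_0=\vn(e_-,e_+)$. Write the linear part of $\gamma_k$ as $R_kA_kR_k'$. Here $R_k,R_k'$ are convergent sequences of rotations, and $A_k=\operatorname{diag}(\lambda_k,1,\lambda_k^{-1})$ in the basis $(e_+,e_0,e_-)$, with $\lambda_k\to\infty$. Put $\xi^+=\lim R_ke_+$ and $\xi^-=\lim R_k'^{-1}e_-$. Define $U_k=(u_+,u_0,u_-)$ by
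\[ \gamma_kO-O=R_k(\lambda_ku_+e_++u_0e_0+u_-e_-). \]
Then $\gamma_k$ sends $O-u_+R_k'^{-1}e_+$ to $O+R_k(u_0e_0+u_-e_-)$. By properness, $\|U_k\|\to\infty$. Assume that $U_k/\|U_k\|\to(\bar u_+,\bar u_0,\bar u_-)$.

Let $\eta_k$ be oriented geodesics with normals $\vn_k$. Suppose that $\eta_k$ converges to the geodesic from $\zeta$ to $\xi^+$, and $\gamma_k^{-1}\eta_k$ to the geodesic from $\xi^-$ to $\zeta'$. By \eqref{eq:ns},
\[ R_k^{-1}\vn_k\to e_0+se_+,\qquad A_k^{-1}R_k^{-1}\vn_k\to e_0+s'e_-, \]
where $s=s(\zeta)$ and $s'=s'(\zeta')$ are affine coordinates on $\partial\Ht\setminus\{\xi^+\}$ and $\partial\Ht\setminus\{\xi^-\}$. Therefore
\begin{equation}\label{eq:affinelimit}
\frac{\vn_k\cdot(\gamma_kO-O)}{\|U_k\|}\longrightarrow\psi(s,s'):=\bar u_0-s\bar u_--s'\bar u_+ .
\end{equation}
The affine function $\psi$ is not identically zero.

Let $f\in\Gamma^0$ satisfy $f\xi^+\ne\xi^-$. For large $k$ the element $\gamma_kf$ is hyperbolic. Its axis $\eta_k$ is as above, with $\zeta=f^{-1}\xi^-$ and $\zeta'=f\xi^+$, since $\gamma_k^{-1}\eta_k=f\eta_k$. Moreover
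\[ 0<\alpha(\gamma_kf)=\vn_k\cdot(\gamma_kO-f^{-1}O)=\vn_k\cdot(\gamma_kO-O)+O(1). \]
So $\psi\ge0$ at this pair $(\zeta,\zeta')$. Now let $f$ run through high powers of hyperbolic elements. Pairs of fixed points of hyperbolic elements are dense among pairs of limit points, so $\psi\ge0$ at all pairs of limit points $\zeta\ne\xi^+$, $\zeta'\ne\xi^-$.

Finally take for $\eta_k$ the geodesic from $x_k$ to $\gamma_kx_k'$. Both limiting geodesics meet $Q$, so each has limit points strictly on both sides. Hence $(s,s')$ lies in the interior of a rectangle on which $\psi\ge0$. Thus $\psi(s,s')>0$, and \eqref{eq:affinelimit} completes the proof.
\end{proof}

\subsection{Levels}
Fix a point $p\in\N(\Gamma)$ which lies on none of the countably many geodesics joining two fixed points of nontrivial elements of $\Gamma$. Put
\[ D(\gamma)=\vn(p,\gamma p)\cdot(\gamma O-O),\qquad D(1)=0. \]
By Proposition~\ref{prop:growth}, each set $\{\gamma: D(\gamma)\le r\}$ is finite.

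\begin{defn*}
An element $h\in\Gamma$ \emph{reaches} $\CP(\ell,v)$ \emph{at level $r$} if
\[ \vn(hp,y)\cdot(v-hO)\le r \]
for some $y\in\overline\ell$ other than $hp$. It reaches it \emph{toward} an endpoint $a$ of $\ell$ if $y$ can be chosen between the foot of $hp$ and $a$, inclusive.
\end{defn*}

Give $\V$ the Euclidean norm which agrees with the inner product on $p^\perp$ and has $p$ as a unit normal. Let $B_r$ be the ball of radius $r$ about $O$. From \eqref{eq:wing} we obtain:
\begin{equation}\label{eq:ball}
\text{if a crooked plane meets }B_r\text{, then }1\text{ reaches it at level }r.
\end{equation}

\section{Crooked ideal polygons}\label{sec:finite}

In this section $H\subset\Gamma$ is a finitely generated nonabelian subgroup with $p\in\N(H)$. We construct a crooked decomposition for $H$ from a packing of $\E$ by convex cylinders.

\subsection{Invariant cylinders}
For each end of $\Ht/H$, choose one fixed point of a corresponding peripheral element. At a funnel, this chooses a direction of spiraling around the boundary of the convex core. Let $A\subset\partial\Ht$ be the union of the $H$-orbits of these points. The stabilizer of $a\in A$ is generated by some $K\in\Gamma^0$. If $K$ is hyperbolic, its other fixed point is not in $A$, since $H$ is torsion-free. No nontrivial element preserves a two-element subset of $A$.

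In coordinates at $a$, let $S_a$ be the set of $s$ for which the geodesic from $a$ to $\vd(s)$ meets $\N(H)$. For a function on $S_a$, its value at a point $x$ means its value at the parameter of the geodesic from $a$ through $x$.

We seek a strictly convex function $q_a$ on $S_a$ such that $K$ permutes the planes $\vn_s\cdot(Y-O)=q_a(s)$. With $u=KO-O$, this means
\[ q_a(Ks)=q_a(s)+\vn_{Ks}\cdot u . \]
If $K$ is parabolic, normalize so that $Ks=s+1$. Then $S_a=\R$, and we may take $K^0=a$, so that $a\cdot u=\alpha(K)$. If $K$ is hyperbolic, normalize so that $Ks=\lambda s$ with $\lambda>1$. Then $S_a$ is an open half-line ending at $0$, and $\ve\cdot u=-\alpha(K)$. In the two cases, for a suitable constant $\kappa$, a solution is
\begin{equation}\label{eq:q}
q_a(s)=\tfrac12\alpha(K)s^2+\kappa s,\qquad q_a(s)=-\frac{\alpha(K)}{\log\lambda}\log|s|+\kappa s .
\end{equation}
Both are strictly convex because $\alpha(K)>0$. Choose these functions for representatives of $A/H$, and transport the families of planes by $H$. For distinct $a,b\in A$, the number
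\[ \gap(a,b)=-\tfrac12\big(q_a(b)+q_b(a)\big) \]
depends only on the $H$-orbit of $\{a,b\}$.

\begin{lemma}\label{lem:gap}
\begin{enumerate}
\item For each $r$, only finitely many $H$-orbits of pairs satisfy $\gap(a,b)\le r$.
\item For each $r$ and $a$, only finitely many cosets $\langle K\rangle h$ in $H$ satisfy $\vn(a,hp)\cdot(hO-O)-q_a(hp)\le r$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose, equivariantly, disjoint closed convex sets $W_a$ avoiding $Hp$. Take a horodisc when $K$ is parabolic, and a small neighborhood of the axis of $K$ otherwise. For each representative $a$, choose a compact fundamental arc for $\langle K\rangle$ on $\partial W_a\cap\N(H)$. Let $Q$ be the union of these arcs and $\{p\}$.

The geodesic from $a$ to a point $x\in A\cup Hp$ leaves $W_a$ at a single point $y$. There is $h\in H$ such that $h^{-1}a$ is a representative and $h^{-1}y$ lies on its arc. By equivariance and compactness,
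\[ q_a(x)=\vn(a,x)\cdot(hO-O)+O(1). \]
Apply this at both ends of the geodesic $ab$. We get points $y\in hQ$ and $y'\in h'Q$, in this order, with
\[ 2\gap(a,b)=\vn(y,y')\cdot(h'O-hO)+O(1). \]
The element $h^{-1}h'$ determines the orbit of $(a,b)$ up to finitely many choices, so Proposition~\ref{prop:growth} gives (1). Applying the estimate at one end only gives (2) in the same way.
\end{proof}

\subsection{Packings}
Choose $c_1\ge0$ such that $\gap\ge-c_1$, and such that each $a$ has a translate $a'\neq a$ with $\gap(a,a')\le c_1$. Choose $c_0$ such that every chord of the graph of $q_a$ over an interval $[s,Ks]$ stays within $c_0$ of the graph. Put $c=c_0+c_1$ and $c_2=c+c_1+1$.

Let $\Theta$ be the set of $H$-invariant functions $\theta$ on pairs of distinct points of $A$ such that
\[ \theta(a,b)=-\theta(b,a),\qquad|\theta|\le c_2,\qquad\theta(a,b)=0\ \text{ if }\gap(a,b)>c . \]
By Lemma~\ref{lem:gap}, $\Theta$ is a finite-dimensional cube. For $\theta\in\Theta$ put
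\[ \tau(a,b)=q_a(b)+\gap(a,b)+\theta(a,b). \]
This is antisymmetric, so the plane $\Pi_{ab}=\{Y:\vn(a,b)\cdot(Y-O)=\tau(a,b)\}$ equals $\Pi_{ba}$. Define
\[ \Omega_a=\{Y\in\E:\ \vn(a,b)\cdot(Y-O)\le\tau(a,b)\text{ for all }b\in A\setminus\{a\}\}. \]
These convex sets are permuted by $H$, and $\Omega_a$ is a union of photons of direction $a$. The plane $\Pi_{ab}$ separates $\Omega_a$ from $\Omega_b$. Thus, for photons $L_a\subset\Omega_a$ and $L_b\subset\Omega_b$,
\begin{equation}\label{eq:positive}
\delta_{ab}\ge0,\quad\text{with equality exactly when both lie in }\Pi_{ab}.
\end{equation}

By \eqref{eq:ns}, the support function $\sigma_a(s)=\sup_{Y\in\Omega_a}\vn_s\cdot(Y-O)$ is the largest convex function on $S_a$ with $\sigma_a(b)\le\tau(a,b)$ for all $b$. Let $\mu_a$ be the minimum over $b$ of $\gap(a,b)+\theta(a,b)$. Considering $(a,a')$ and $(a',a)$ shows that $\mu_a\le c_1$. Interpolating along the $K$-orbit of a minimizing $b$ then gives
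\begin{equation}\label{eq:support}
q_a+\mu_a\le\sigma_a\le q_a+c .
\end{equation}
So the constraint at $b$ is strict and redundant if $\gap(a,b)>c$, or if $\theta(a,b)=c_2$. It follows that $\sigma_a$ is piecewise affine and depends continuously on $\theta$. Its breakpoints form a nonempty $K$-invariant set, contained in a discrete subset of $S_a$ which is independent of $\theta$.

Let $F_{ab}$ be the face of $\Omega_a$ with outward normal $\vn(a,b)$. It has the form
\[ F_{ab}=Y+\R a+[0,1]f_{ab}, \]
where $f_{ab}$ is a nonnegative multiple of $b$. The values of $a\cdot(Y-O)$ on $F_{ab}$ fill the interval between the one-sided derivatives of $\sigma_a$ at $b$. So $f_{ab}\ne0$ exactly when $b$ is a breakpoint, and in that case $F_{ab}\subset\Pi_{ab}$.

Let $v_{ab}$ be the point $Y\in\Pi_{ab}$ at which $a\cdot(Y-O)$ and $b\cdot(Y-O)$ take their middle values on $F_{ab}$ and $F_{ba}$, respectively. Both $f_{ab}$ and $v_{ab}$ are continuous in $\theta$. Let $\CP_{ab}$ be the crooked plane with geodesic $ab$ and vertex $v_{ab}$.

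\begin{lemma}\label{lem:finitereach}
Given $a,b$ and $r$, only finitely many $h\in H$ reach $\CP_{ab}$ at level $r$ for some $\theta\in\Theta$.
\end{lemma}
\begin{proof}
Write $v=v_{ab}$, and let $s\in S_a$ be the parameter of $hp$. Then
\[ \vn(hp,a)\cdot(v-hO)=\big[\vn_s\cdot(hO-O)-q_a(s)\big]+\big[q_a(s)-\vn_s\cdot(v-O)\big]. \]
The first bracket is bounded below and tends to infinity with the coset $\langle K\rangle h$, by Lemma~\ref{lem:gap}. The slope $a\cdot(v-O)$ is a subgradient of $\sigma_a$, so by \eqref{eq:q} and \eqref{eq:support} it lies in the open interval $q_a'(S_a)$. As $\theta$ varies, it stays in a compact subset of that interval. Hence the second bracket is bounded below and tends to infinity at both ends of $S_a$, uniformly in $\theta$. So the sum tends to infinity as $h\to\infty$.

The same holds with $b$ in place of $a$. For $y$ on the geodesic $ab$, we have $\vn(hp,y)=\lambda\vn(hp,a)+\lambda'\vn(hp,b)$ with $\lambda,\lambda'\ge0$ and $\lambda+\lambda'\ge1$. The lemma follows.
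\end{proof}

\subsection{Balancing the faces}
We shall choose $\theta$ so that faces meet in pairs. We also prescribe the ratio of their sizes, for use in \S\ref{sec:uniform}.

\begin{defn*}
A point $y$ of the geodesic $ab$ is \emph{admissible} if the following holds for every $r$, together with the same condition with $a$ and $b$ exchanged.
\begin{itemize}
\item[(W)] Suppose $h\in H$ reaches $\CP_{ab}$ toward $a$ at level $r$, and $y$ lies strictly between the foot of $hp$ and $a$. Then some $h'\in H$ reaches $\CP_{ab}$ toward $b$ at level $r$, and the foot of $h'p$ is $y$ or lies between $y$ and $a$.
\end{itemize}
\end{defn*}

\begin{lemma}\label{lem:admissible}
The admissible points form a nonempty compact interval, which depends upper semicontinuously on $\theta$.
\end{lemma}
\begin{proof}
Order the geodesic from $b$ to $a$. Let $y^a(r)$ be the first foot among the elements which reach $\CP_{ab}$ toward $a$ at level $r$, or $a$ if there are none. Let $y^b(r)$ be the last foot among those which reach it toward $b$, or $b$ if there are none. A point is admissible exactly when it lies, for every $r$, in the closed interval with ends $y^a(r)$ and $y^b(r)$.

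Since $y^a$ is nonincreasing and $y^b$ is nondecreasing, any two of these intervals meet. For large $r$ they lie in a compact set independent of $\theta$, by Lemma~\ref{lem:finitereach}. So their intersection is a nonempty compact interval.

Finally, the least level at which a given $h$ reaches $\CP_{ab}$ toward a given end is continuous in $\theta$. By Lemma~\ref{lem:finitereach}, only finitely many $h'$ occur below any given level. So (W) is a closed condition on $(\theta,y)$.
\end{proof}

\begin{prop}\label{prop:balanced}
There is $\theta\in\Theta$ such that, for every pair $a,b$, either $f_{ab}=f_{ba}=0$, or $f_{ab}+f_{ba}$ is timelike and represents an admissible point.
\end{prop}
\begin{proof}
Choose one ordered pair $(a,b)$ for each coordinate of the cube. Consider the compact interval
\[ E_{ab}(\theta)=\big\{|f_{ab}\cdot y|-|f_{ba}\cdot y|:\ y\text{ admissible}\big\}. \]
Send $\theta$ to the product of the intervals $\theta(a,b)+E_{ab}(\theta)$, each projected to $[-c_2,c_2]$. This correspondence has a closed graph and nonempty convex values. By Kakutani's theorem~\cite{Ka} it has a fixed point $\theta$.

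If $\theta(a,b)=c_2$, then $f_{ab}=0$, so $E_{ab}$ contains no positive number. Likewise, if $\theta(a,b)=-c_2$, it contains no negative number. Hence $0\in E_{ab}(\theta)$ in every case. Now $f_{ab}\cdot y=f_{ba}\cdot y$ holds exactly when both vectors vanish or their sum is a positive multiple of $y$. For pairs with $\gap>c$, both vectors vanish.
\end{proof}

\subsection{Edges and tiles}
Fix $\theta$ as in Proposition~\ref{prop:balanced}. Call the geodesic $ab$ an \emph{edge} if $f_{ab}\neq0$. Then $F_{ab}\cap F_{ba}$ is a rectangle in $\Pi_{ab}$ with sides $f_{ab},f_{ba}$ and center $v_{ab}$. There are finitely many orbits of edges. Call the components of the complement of the edges in $\N(H)$ \emph{tiles}.

\begin{prop}\label{prop:tiles}
Edges do not cross, and every tile is an ideal polygon with finitely many sides. Each tile $P$ has a \emph{center} $v_P\in\E$, depending equivariantly on $P$, with the following property. If $P,P'$ are adjacent along an edge $e=ab$, then $v_{P'}-v_P$ is the vector $w_e$ of a strip along $e$, oriented from $P$ to $P'$. The waist of this strip is admissible, and $v_{ab}$ is the midpoint of $v_P$ and $v_{P'}$.
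\end{prop}
\begin{proof}
Suppose the edges $ac$ and $bd$ cross. Choose photons $L_a,L_c,L_b,L_d$ in the relative interiors of $F_{ac},F_{ca},F_{bd},F_{db}$. Then $\delta_{ac}=\delta_{bd}=0$. Lemma~\ref{lem:identities}(1) and \eqref{eq:positive} give $L_a\subset\Pi_{ab}$. But $\Pi_{ac}$ is the only supporting plane of $\Omega_a$ along $L_a$, a contradiction.

The edges therefore project to finitely many disjoint simple arcs, which run into the cusps or spiral in the chosen directions. Complete them to an ideal triangulation, and lift it to a triangulation of $\N(H)$ with vertex set $A$.

Let $P$ be a tile. It is convex and is a union of triangles. At each of its vertices $a$, it fills the corner between two consecutive edges, and this corner contains finitely many triangles. The two corresponding faces of $\Omega_a$ meet along a photon $L_a$. These photons satisfy:
\begin{itemize}
\item $\delta_{ab}\ge0$, with equality when $ab$ is a side of $P$.
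\item $\delta_{ab}\le B$ for some constant $B$ whenever $ab$ is a side of a triangle in $P$, since there are finitely many orbits of triangles.
\item For fixed $a$, only finitely many vertices $d$ of $P$ have $\delta_{ad}\le B$. Indeed $\delta_{ad}\ge2\gap(a,d)-2c$ by \eqref{eq:support}, and the vertices $d$ lie in a compact interval of $S_a$.
\end{itemize}

Fix a vertex $a$. Choose a finite polygon $P_0\subset P$, made of triangles, which contains all triangles of $P$ at $a$ and at the vertices $d$ with $\delta_{ad}\le B$. List its other vertices in order as $\vd(s_0),\dots,\vd(s_m)$ and apply Lemma~\ref{lem:identities}(2). Since $\delta_{a0}=\delta_{am}=0$, we have $I_{0m}\ge0$. If the vertices $j,j+1$ span a side of $P$, then $I_{j,j+1}\le0$. If not, then $\delta_{aj}>B\ge\delta_{j,j+1}$, so $I_{j,j+1}<0$. Hence the second case does not occur, and every $I_{j,j+1}$ vanishes. Thus $P=P_0$, and $\delta_{aj}=0$ for all $j$.

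As $a$ was arbitrary, the photons of $P$ meet pairwise. No three of their directions are coplanar, so they have a common point $v_P$.

If $P,P'$ are adjacent along $ab$, then $v_P$ and $v_{P'}$ are opposite corners of $F_{ab}\cap F_{ba}$. So $w=v_{P'}-v_P$ is of the form $\pm f_{ab}\pm f_{ba}$. For a third vertex $d$ of $P$, \eqref{eq:positive} gives $\vn(d,a)\cdot w\ge0$ and $\vn(d,b)\cdot w\ge0$. These inequalities determine both signs, and show that $w$ is the vector of the strip with $\va=f_{ba}$ and $\vb=f_{ab}$.
\end{proof}

\subsection{Finitely generated groups}
For an edge $e=ab$, write $v_e=v_{ab}$ and $\CP_e=\CP_{ab}$.

\begin{thm}\label{thm:finite}
Let $H$ be a finitely generated nonabelian free group of isometries acting properly on $\E$. Choose a direction of spiraling at each boundary component of the convex core of $\Ht/H$. Then the interior of the core has a decomposition into finitely many ideal polygons, spiraling in these directions, whose lifted edges are the geodesics of a crooked decomposition for $H$.
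\end{thm}
\begin{proof}
Apply the construction above with $\Gamma=H$. For distinct edges, $v_{e'}-v_e$ is the sum of $w_e/2$, $w_{e'}/2$ and the vectors of the strips between them. So the $\CP_e$ are disjoint, by Lemma~\ref{lem:disjoint}. They form a locally finite family, by \eqref{eq:ball} and Lemma~\ref{lem:finitereach}. By \S\ref{sec:decomp}, their dual tree is the dual tree of the tiling. The group $H$ acts freely on it, since $H$ is torsion-free and the tiles are finite polygons.
\end{proof}

Thus $\E/H$ is a finite union of \emph{crooked ideal polygons}, each bounded by disjoint crooked planes whose geodesics bound an ideal polygon. For the one-holed torus, the only possibilities are two triangles or one quadrilateral, as in \cite{CDG3}.

\section{Uniform estimates}\label{sec:uniform}

Write $\Gamma$ as an increasing union of finitely generated nonabelian subgroups $\Gamma_n$. We may assume that $\N(\Gamma_1)$ contains the closed disc $Q_0$ of some radius $2\rho>0$ about $p$. Apply \S\ref{sec:finite} to each $\Gamma_n$. This section shows that the resulting strips do not degenerate. All constants are independent of $n$, and statements are understood for large $n$.

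\subsection{Bounds on compact sets}
Let $\va_e,\vb_e$ be the null vectors of the strip along an edge $e$.

\begin{lemma}\label{lem:mass}
For compact $Q\subset\N(\Gamma)$, the sum of $|p\cdot\va_e|+|p\cdot\vb_e|$ over the edges meeting $Q$ is bounded. The centers of the tiles meeting $Q$, and the points $v_e$ for the edges meeting $Q$, stay in a bounded subset of $\E$.
\end{lemma}
\begin{proof}
Every geodesic meeting $Q$ is crossed transversely by the axis of some $\gamma\in\Gamma^0$, with the axis contained in $\N(\Gamma)$. By compactness, finitely many compact segments of such axes suffice. Moreover, each geodesic crosses one of them whose normal $\vn$ satisfies $|\vn\cdot x|\ge\epsilon|p\cdot x|$ at both endpoints $x$ of the geodesic, for a fixed $\epsilon>0$. By Proposition~\ref{prop:tiles}, the total cost of the strips crossing one period of the axis of $\gamma$ is $\alpha(\gamma)$. This proves the first assertion.

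Enlarge $Q$ to a convex set containing $p,\gamma_1p,\gamma_2p$, where $\gamma_1,\gamma_2\in\Gamma^0$ are hyperbolic with distinct axes. Let $X_n$ be the center of the tile containing $p$. The other points in question are at bounded distance from $X_n$. In particular $\gamma_1X_n-X_n$ and $\gamma_2X_n-X_n$ are bounded. The linear parts of $\gamma_1,\gamma_2$ have no common nonzero fixed vector, so $X_n$ is bounded.
\end{proof}

Let $C_1$ bound $\|X_n-O\|$. Let $h\in\Gamma_n$, let $e$ be an edge, and let $y\in\overline e$. Write $e_1,\dots,e_m=e$ for the edges which separate $hp$ from $e$, followed by $e$ itself. With $\vn=\vn(hp,y)$,
\begin{equation}\label{eq:sum}
\vn\cdot(v_e-hO)=\vn\cdot(hX_n-hO)+\sum_{j<m}\vn\cdot w_{e_j}+\tfrac12\,\vn\cdot w_e .
\end{equation}
The first term is at most $C_1$ in absolute value, and the others are nonnegative. So if $h$ reaches $\CP_e$ at level $r$ by the ray to $y$, it reaches every $\CP_{e_j}$ at level $r$ by the same ray. The total cost of $e_1,\dots,e_m$ along that ray is then at most
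\[ R:=2(r+C_1). \]
Similarly, $D(h^{-1}h')$ differs by at most $2C_1$ from the total cost, along the geodesic from $hp$ to $h'p$, of the edges separating these two points.

\subsection{Coordinates along a ray}\label{sec:ray}
Suppose that $1$ reaches $\CP_e$ at level $r\ge0$ by the ray to $y$. By Lemma~\ref{lem:mass}, the edges which meet $Q_0$ have bounded total cost along any geodesic through $p$. We discard them from $e_1,\dots,e_m$.

Use the upper halfplane, with $p=i$ and the ray pointing toward $0$. The remaining edges are nested semicircles with endpoints $a_j\le0\le b_j$, where $b_j-a_j\le1/\sinh2\rho$. Write the null vectors of their strips as $u_j^-\vd(a_j)$ and $u_j^+\vd(b_j)$. Then
\begin{equation}\label{eq:ray}
\sum_j\big(u_j^-|a_j|+u_j^+b_j\big)\le R .
\end{equation}

Measure position along $e_j$ by signed distance from its top, increasing toward $a_j$. The foot of $z\in\Ht$ has position $\log(|z-b_j|/|z-a_j|)$, which is bounded when $z=p$. By \eqref{eq:horo}, the waist has position $\frac12\log(u_j^-/u_j^+)$. If $|a_j|\le b_j$, the ray meets $\overline{e_j}$ between the foot of $p$ and $a_j$. In that case $1$ reaches $\CP_{e_j}$ toward $a_j$ at level $r$.

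Finally, suppose $x$ is real and bounded. Since $|\vn(p,z)\cdot\vd(x)|$ is $|p\cdot\vd(x)|$ times the sine of the angle at $p$ between $x$ and $z$,
\begin{equation}\label{eq:angle}
|\vn(p,z)\cdot\vd(x)|\le C|x-z| .
\end{equation}

\subsection{Overlaps}
An \emph{overlap of level $r$} consists of an edge $e=ab$ and elements $h,h'\in\Gamma_n$ such that:
\begin{itemize}
\item $h$ reaches $\CP_e$ toward $a$ at level $r$;
\item $h'$ reaches $\CP_e$ toward $b$ at level $r$;
\item the foot of $h'p$ lies between the foot of $hp$ and $a$.
\end{itemize}
Its \emph{length} is the distance between the two feet. The definition is symmetric in $(h,a)$ and $(h',b)$. The next proposition is the main estimate of the paper.

\begin{prop}\label{prop:overlap}
The lengths of the overlaps of level $r$ are bounded by a constant $\kappa(r)$.
\end{prop}
\begin{proof}
We may assume $r\ge0$. By Lemma~\ref{lem:finitereach}, there are finitely many overlaps of level $r$ modulo $\Gamma_n$. Choose one of maximal length $\Delta$. We may assume that $\Delta$ is large and $h=1$. Put $z=h'p$. We shall show that
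\begin{equation}\label{eq:goal}
D(h')\le C(R+1).
\end{equation}
Here and below, $C$ denotes constants independent of $n$ and $\Delta$. This confines $h'$ to a finite set depending only on $r$. Since $\Delta$ is at most the distance from $p$ to $h'p$, the proposition follows.

An edge separating $p$ from $z$ either equals $e$, or separates $p$ from $e$, or separates $z$ from $e$. By symmetry, it suffices to bound the total cost along $pz$ of the edges of the first two kinds. This is clear if $e$ meets $Q_0$, since then they all do. Otherwise use the coordinates of \S\ref{sec:ray} for a ray by which $1$ reaches $\CP_e$ toward $a$. After a reflection, $a=a_m$ and $b=b_m$, with $|a|\le b$.

Put $\epsilon=e^{-\Delta}b$. The position of the foot of $z$ on $e$ is $\Delta+O(1)$, so $|z-a|\le C\epsilon$. By \eqref{eq:angle}, the cost of $e_j$ along $pz$ is at most
\[ C\big(u_j^-|a_j|+u_j^+b_j+\epsilon u_j^-\big). \]
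In view of \eqref{eq:ray}, it remains to bound $\epsilon\sum u_j^-$.

Fix a small $\eta>0$, depending only on $\rho$. Call $j$ \emph{bad} if
\[ |a_j|<\eta\epsilon\qquad\text{and}\qquad u_j^+<\eta^2u_j^- . \]
The other indices contribute at most $\eta^{-2}R$ to $\epsilon\sum u_j^-$, by \eqref{eq:ray}.

Let $j$ be bad. Then $1$ reaches $\CP_{e_j}$ toward $a_j$ at level $r$. The waist of $e_j$ has position greater than $\log(1/\eta)$, so it lies beyond the foot of $p$. By (W), some $h_j$ reaches $\CP_{e_j}$ toward $b_j$ at level $r$, with the foot of $z_j=h_jp$ at or beyond the waist. This is an overlap, so its length is at most $\Delta$. Hence the foot of $z_j$ has position between $\log(1/\eta)$ and $\Delta+C$. It follows that
\[ C^{-1}e^{-\Delta}b_j\le|z_j-a_j|\le3\eta b_j, \]
with $C$ independent of $\eta$. Since $|a_k|<\eta e^{-\Delta}b_j$ for every bad $k$, we obtain for small $\eta$
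\begin{equation}\label{eq:zj}
C^{-1}e^{-\Delta}b_j\le|z_j|\le4\eta b_j,\qquad|a_k|\le C\eta|z_j| .
\end{equation}

For $\beta=2^lb$ with $l\ge0$, let $J_\beta$ be the set of bad $j$ with $\beta\le b_j<2\beta$. We claim that
\begin{equation}\label{eq:group}
\sum_{k\in J_\beta}u_k^-\le C(R+1)e^\Delta/\beta .
\end{equation}
Let $j\in J_\beta$, and rescale the halfplane by $1/|z_j|$. By \eqref{eq:zj}, the edges $e_k$ with $k\in J_\beta$ are then as close as we like to the imaginary axis, if $\eta$ is small. Their endpoints $a_k$ are near $0$, and their endpoints $b_k$ are near $\infty$. There are two cases.

Suppose first that some $z_j$, with $j\in J_\beta$, lies within distance $\rho$ of the imaginary axis. Then all these edges meet $h_jQ_0$. By \eqref{eq:horo}, $|z_j\cdot\vd(a_k)|\ge|z_j|/8$. Lemma~\ref{lem:mass}, translated by $h_j$, gives $|z_j|\sum u_k^-\le C$. With \eqref{eq:zj}, this proves \eqref{eq:group}.

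Suppose instead that every such $z_j$ is at distance greater than $\rho$ from the axis. Then $z_j$ is either below all these semicircles or above all of them. Let $\vn$ be the normal to a ray by which $h_j$ reaches $\CP_{e_j}$ toward $b_j$. We have
\begin{equation}\label{eq:lower}
|\vn\cdot\vd(a_k)|\ge|z_j|/C\qquad(k\in J_\beta).
\end{equation}
To see this, rescale and let $\eta\to0$. A limit of the rays joins a point of the closed unit semicircle, other than $i$, to a point of $[i,i\infty]$. The geodesic through these two points does not end at $0$, so its normal is not orthogonal to $\vd(0)$. Compactness gives \eqref{eq:lower} for small $\eta$.

If $z_j$ is below the semicircles, its ray crosses every $e_k$ with $k\in J_\beta$ and $k\ge j$. If it is above them, its ray crosses those with $k\le j$. The total cost along the ray is at most $R$. So by \eqref{eq:zj} and \eqref{eq:lower}, the sum of $u_k^-$ over these $k$ is at most $CRe^\Delta/\beta$. Use the least $j$ of the first kind and the greatest $j$ of the second kind. Together they account for all of $J_\beta$, which proves \eqref{eq:group}.

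Summing \eqref{eq:group} over $l\ge0$ bounds the sum of $u_j^-$ over bad $j$ by $C(R+1)/\epsilon$. This proves \eqref{eq:goal}.
\end{proof}

Combining this with (W) gives:
\begin{equation}\label{eq:waist}
\parbox{0.82\textwidth}{if $h$ reaches $\CP_e$ toward $a$ at level $r$, then the waist of $e$ lies at most $\kappa(r)$ beyond the foot of $hp$ in the direction of $a$.}
\end{equation}

\subsection{The dual trees}
Let $\T_n$ be the dual tree of the $n$-th tiling, with the edge dual to $e$ given length $\sqrt{w_e\cdot w_e}$. Define $v_n\colon\T_n\to\E$ by sending each vertex to the center of its tile and extending affinely. A point $t$ interior to the edge dual to $e$ determines a crooked plane $\CP_n(t)=\CP(e,v_n(t))$. It also determines a \emph{unit strip}, namely the strip along $e$ rescaled so that $w\cdot w=1$.

Let $t_h$ be the vertex whose tile contains $hp$. Let $Z_r(h)$ be the union of $t_h$ and the closed edges $e$ such that $h$ reaches $\CP_e$ at level $r$. By \eqref{eq:sum}, it is a subtree.

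Suppose that $h$ reaches $\CP_n(t)$ at level $r\ge0$, where $t$ is interior to $e$. Orient $e$ away from $t_h$. Formula \eqref{eq:sum}, with the appropriate fraction in place of $\frac12$, shows the following.
\begin{enumerate}
\item[(Z1)] The initial vertex of $e$ lies in $Z_r(h)$.
\item[(Z2)] If $t$ is at least half of the way along $e$, then $e\subset Z_r(h)$.
\item[(Z3)] If $t$ is at least a third of the way along $e$, then $e\subset Z_{2r+3C_1}(h)$.
\end{enumerate}

\begin{prop}\label{prop:key}
For each $r\ge0$ there is $C(r)$ with the following property. Let $h,h'\in\Gamma_n$, and let $\pi$ be the shortest path from $Z_r(h)$ to $Z_r(h')$, which is empty if they meet. Then $D(h^{-1}h')$ is at most $C(r)$ plus the total cost of the edges of $\pi$ along the geodesic from $hp$ to $h'p$.
\end{prop}
\begin{proof}
The path from $t_h$ to $t_{h'}$ is covered by an initial segment in $Z_r(h)$, the path $\pi$, and a final segment in $Z_r(h')$. By symmetry it suffices to bound the cost of the initial segment, and we may assume $h=1$.

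Use the coordinates of \S\ref{sec:ray} for the last edge of that segment. The geodesic from $p$ to $h'p$ crosses $e_j$, so by \eqref{eq:angle} the cost of $e_j$ along it is at most $C(u_j^-+u_j^+)(b_j-a_j)$. If $|a_j|\le b_j$, then \eqref{eq:waist} gives $u_j^-\le Ce^{2\kappa(r)}u_j^+$, and the cost is at most $Ce^{2\kappa(r)}u_j^+b_j$. Otherwise the cost is at most $Ce^{2\kappa(r)}u_j^-|a_j|$, in the same way. Now apply \eqref{eq:ray}.
\end{proof}

\begin{cor}\label{cor:uniform}
\begin{enumerate}
\item For each $r\ge0$ there is a finite set $\Phi_r\subset\Gamma$ such that $h^{-1}h'\in\Phi_r$ whenever $Z_r(h)$ meets $Z_r(h')$. In particular this holds if $h$ and $h'$ both reach some $\CP_n(t)$ at level $r$.
\item The unit strips of the edges which meet a compact set $Q\subset\N(\Gamma)$ stay in a compact set of strips.
\end{enumerate}
\end{cor}
\begin{proof}
For (1), take $\Phi_r=\{\gamma:D(\gamma)\le C(r)\}$. If $h,h'$ both reach $\CP_n(t)$, their subtrees meet. This follows from (Z1) when $t_h,t_{h'}$ lie on the same side of $t$, and from (Z1) and (Z2) otherwise.

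For (2), the points $v_e$ are bounded by Lemma~\ref{lem:mass}. So $1$ reaches $\CP_e$ toward both ends at a bounded level. By \eqref{eq:waist}, the waist stays at bounded distance from the foot of $p$.
\end{proof}

\section{Proper affine deformations}\label{sec:proper}

We now let $n\to\infty$. The limit is a family of crooked planes which is usually not locally finite. We select a crooked decomposition from it.

\subsection{Limit planes}
For distinct $g,g'\in\Gamma$, parametrize the path from $t_g$ to $t_{g'}$ in $\T_n$ by arclength on $[0,l_n]$. Its edges cross the segment from $gp$ to $g'p$, which is a compact subset of $\N(\Gamma)$. By Lemma~\ref{lem:mass} and Corollary~\ref{cor:uniform}(2), the lengths $l_n$ are bounded, and the maps $s\mapsto v_n(s)$ are uniformly bounded and uniformly Lipschitz. The two endpoints of the geodesic $\ell_n(s)$ of $\CP_n(s)$ are monotone functions of $s$.

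By the theorems of Arzel\`a--Ascoli and Helly, we may pass to one subsequence along which the following holds for all pairs $g,g'$. The lengths $l_n$ converge to some $l$, and $v_n(s)$ converges to some $v(s)$. The endpoints of $\ell_n(s)$ converge to monotone functions at all continuity points of the latter, and so define geodesics $\ell(s)$.

A \emph{limit plane} is a crooked plane $\CP(\ell(s),v(s))$, where $s\in(0,l)$ is such a continuity point. It is the limit of $\CP_n(s_n)$ for any nonvertex parameters $s_n\to s$. The set $\G$ of limit planes is $\Gamma$-invariant, and their geodesics do not cross.

\begin{lemma}\label{lem:limit}
\begin{enumerate}
\item The geodesic of a limit plane has trivial stabilizer in $\Gamma$.
\item Limit planes with distinct geodesics are disjoint.
\item For each $r$, only finitely many elements of $\Gamma$ reach a given limit plane at level $r$.
\end{enumerate}
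\end{lemma}
\begin{proof}
(1) The geodesic $\ell$ of a limit plane $\CP$ meets $\N(\Gamma)$. By Lemma~\ref{lem:mass}, the limit planes with geodesic $\ell$ have bounded vertices. If $\gamma\ell=\ell$, these include all the $\gamma^k\CP$. Properness then forces $\gamma=1$.

(2) Let $\CP_n(t_n)\to\CP(\ell,v)$ and $\CP_n(t_n')\to\CP(\ell',v')$, with $\ell\ne\ell'$. Let $s$ be the parameter of the first plane. Given a neighborhood of $\ell$, continuity at $s$ provides $\eta>0$ such that, for large $n$, it contains all geodesics with parameter in $[s-\eta,s+\eta]$. An edge which branches off the interior of this interval has both endpoints near a single endpoint of $\ell$.

So if the neighborhood is small, $t_n'$ neither lies on the interval nor branches off it. The path from $t_n$ to $t_n'$ therefore begins by running to one end of the interval. The same holds near $t_n'$.

All edges of this path meet a fixed compact subset of $\N(\Gamma)$. Push its length measure forward to the space of unit strips. By Lemma~\ref{lem:mass} and Corollary~\ref{cor:uniform}(2), a subsequence converges to a finite, compactly supported measure $\nu$ with $v'-v=\int w\,d\nu$. We have just shown that $\nu$ gives positive mass to the strips whose geodesics lie in any neighborhood of $\ell$, and likewise for $\ell'$. Lemma~\ref{lem:disjoint} applies.

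(3) An element which reaches the limit plane at level $r$ reaches its approximations at level $r+1$, for large $n$. Apply Corollary~\ref{cor:uniform}(1).
\end{proof}

\subsection{Cutting far from the base point}
For $r\ge1$, let $\G_r$ be the set of limit planes which no element of $\Gamma$ reaches at level $r$. It is $\Gamma$-invariant. Put $\G_0=\G$.

\begin{prop}\label{prop:cut}
Every nontrivial element of $\Gamma$ is cut by a limit plane. For each $r\ge1$ there is a finitely generated subgroup $H_r\subset\Gamma$ such that every element not conjugate into $H_r$ is cut by a member of $\G_r$.
\end{prop}
\begin{proof}
Let $\gamma\neq1$. It acts hyperbolically on $\T_n$, and its axis meets the path from $t_1$ to $t_\gamma$ in a fundamental segment $\lambda_n=[t,\gamma t]$. The points $v_n(t)$ are bounded, and $\|\gamma v_n(t)-v_n(t)\|$ is at most a constant times the length of $\lambda_n$. Since $\gamma$ fixes no point of $\E$, these lengths are bounded below by some $\eta_0>0$.

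Along a subsequence, the parameter intervals of the $\lambda_n$ converge to an interval of positive length. Each continuity point inside it gives a limit plane whose geodesic bounds a halfplane $\mathfrak h$ with $\gamma\mathfrak h\subset\mathfrak h$. The inclusion is strict by Lemma~\ref{lem:limit}(1). This proves the first assertion.

Put $r'=2(r+1)+3C_1$. Let $H_r$ be generated by the finite set $\{g:D(g)\le C(r')+1\}$, and suppose that $\gamma$ is not conjugate into $H_r$. Put
\[ U_n=\bigcup_{h\in\Gamma_n}Z_{r'}(h). \]

By Lemma~\ref{lem:mass}, the segment $\lambda_n\cup\gamma\lambda_n$ lies in $Z_{r''}(1)$ for some $r''\ge r'$ independent of $n$. So $Z_{r'}(h)$ can meet this segment only if $h$ lies in the finite set $\Phi_{r''}$. By Proposition~\ref{prop:key} and Corollary~\ref{cor:uniform}(2), there is therefore $\eta\in(0,\eta_0)$, independent of $n$, with the following property. If $Z_{r'}(h)$ and $Z_{r'}(h')$ are joined by a subpath of $\lambda_n\cup\gamma\lambda_n$ of length less than $\eta$, possibly a single point, then $h^{-1}h'\in H_r$.

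Suppose that every component of the complement of $U_n$ in the axis had length less than $\eta$. Then some point $t'\in\lambda_n$ lies in some $Z_{r'}(h)$. Walking from $t'$ to $\gamma t'$, we find elements $h=h_0,h_1,\dots,h_k=\gamma h$ with every $h_j^{-1}h_{j+1}\in H_r$. So $h^{-1}\gamma h\in H_r$, contrary to assumption.

Hence the axis contains a path $\pi_n$ of length at least $\eta$, made of whole edges, whose interior misses $U_n$. Let $t$ be a nonvertex point in the middle third of $\pi_n$. We claim that no $h\in\Gamma_n$ reaches $\CP_n(t)$ at level $r+1$. Otherwise, by (Z1), the edge containing $t$ has its initial vertex in $U_n$, so that vertex is an end of $\pi_n$. Then $t$ is at least a third of the way along this edge, and (Z3) puts the edge in $U_n$. This contradiction proves the claim.

Translating by a power of $\gamma$, we obtain an interval of length $\eta/6$ in $\lambda_n$ whose planes are reached by no element of $\Gamma_n$ at level $r+1$. Pass to a subsequence along which these intervals converge. A continuity point inside the limit interval gives a member of $\G_r$ which cuts $\gamma$.
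\end{proof}

\subsection{Geometric tameness}

\begin{thm}\label{thm:main}
Let $\Gamma$ be a nonabelian free group of isometries of $\E$, of finite or infinite rank. Then $\Gamma$ acts properly if and only if it has a crooked decomposition. In particular, every Margulis spacetime has a fundamental polyhedron bounded by disjoint crooked planes.
\end{thm}
\begin{proof}
A crooked decomposition is locally finite and $\Gamma$ acts freely on its dual tree, so its existence implies properness.

Conversely, suppose $\Gamma$ acts properly. Enlarge the groups $H_1,H_2,\dots$ of Proposition~\ref{prop:cut} so that they increase and exhaust $\Gamma$, and put $H_0=\{1\}$. We construct invariant families
\[ \emptyset=\mathscr F_0\subset\mathscr F_1\subset\mathscr F_2\subset\dots\subset\G \]
with these properties:
\begin{itemize}
\item $\mathscr F_k$ consists of finitely many orbits, and its members have distinct geodesics;
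\item $\mathscr F_k\setminus\mathscr F_{k-1}\subset\G_{k-1}$;
\item every nontrivial element of $H_k$ is cut by a member of $\mathscr F_k$.
\end{itemize}
By Lemma~\ref{lem:limit} and \eqref{eq:ball}, a family with the first property is disjoint and locally finite. So it has a dual tree, on which $\Gamma$ acts with trivial edge stabilizers.

Start from $\mathscr F_{k-1}$, and suppose that a nontrivial $\gamma\in H_k$ is not yet cut. Then $\gamma$ is not conjugate into $H_{k-1}$, so some $\CP\in\G_{k-1}$ cuts it. Whether a plane cuts $\gamma$ depends only on its geodesic, so the geodesic of $\CP$ is new. Add the orbit of $\CP$ to the family. Its members have distinct geodesics, by Lemma~\ref{lem:limit}(1). Repeat as long as possible.

This process stops. Since edge stabilizers are trivial, representatives of the conjugacy classes of nontrivial vertex stabilizers in $H_k$ are the factors in a free product decomposition of $H_k$, together with a free group. Consider the sum of $2\operatorname{rank}G-1$ over these representatives $G$. Each step refines the tree. It therefore replaces each $G$ by groups $G_1,\dots,G_m$ with $G=G_1*\dots*G_m*F$ and $F$ free. Since $\gamma$ changes from elliptic to hyperbolic, at least one of these decompositions is nontrivial, and the sum strictly decreases. This defines $\mathscr F_k$.

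Let $\mathscr F=\bigcup_k\mathscr F_k$. Its members are disjoint. For an integer $r\ge1$, no member of $\G_r$ meets $B_r$, by \eqref{eq:ball}. So the members of $\mathscr F$ which meet $B_r$ belong to $\mathscr F_r$, and there are finitely many of them. Thus $\mathscr F$ is locally finite. Every nontrivial element of $\Gamma$ is cut by a member of $\mathscr F$, so $\Gamma$ acts freely on the dual tree. Hence $\mathscr F$ is a crooked decomposition, and \S\ref{sec:decomp} gives the fundamental polyhedron.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ab} H. Abels, \emph{Properly discontinuous groups of affine transformations: a survey}, Geom. Dedicata \textbf{87} (2001), 309--333.

\bibitem{Be} A. F. Beardon, \emph{The geometry of discrete groups}, Springer, 1983.

\bibitem{BCDG} J.-P. Burelle, V. Charette, T. Drumm and W. Goldman, \emph{Crooked halfspaces}, Enseign. Math. \textbf{60} (2014), 43--78.

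\bibitem{CD} V. Charette and T. Drumm, \emph{The Margulis invariant for parabolic transformations}, Proc. Amer. Math. Soc. \textbf{133} (2005), 2439--2447.

\bibitem{CDG1} V. Charette, T. Drumm and W. Goldman, \emph{Affine deformations of a three-holed sphere}, Geom. Topol. \textbf{14} (2010), 1355--1382.

\bibitem{CDG2} V. Charette, T. Drumm and W. Goldman, \emph{Finite-sided deformation spaces of complete affine $3$-manifolds}, arXiv:1107.2862.

\bibitem{CDG3} V. Charette, T. Drumm and W. Goldman, \emph{Proper affine deformations of two-generator Fuchsian groups}, arXiv:1501.04535.

\bibitem{Ch1} S. Choi, \emph{Deformations of Margulis space-times with parabolics}, arXiv:2407.05932.

\bibitem{Ch2} S. Choi, \emph{The stability of Margulis space-times with parabolic holonomy elements}, arXiv:2606.11694.

\bibitem{ChDG} S. Choi, T. Drumm and W. Goldman, \emph{Tameness of Margulis space-times with parabolics}, arXiv:1710.09162.

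\bibitem{DGK1} J. Danciger, F. Gu\'eritaud and F. Kassel, \emph{Geometry and topology of complete Lorentz spacetimes of constant curvature}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016), 1--56.

\bibitem{DGK2} J. Danciger, F. Gu\'eritaud and F. Kassel, \emph{Margulis spacetimes via the arc complex}, Invent. Math. \textbf{204} (2016), 133--193.

\bibitem{Dr} T. Drumm, \emph{Fundamental polyhedra for Margulis space-times}, Topology \textbf{31} (1992), 677--683.

\bibitem{DG1} T. Drumm and W. Goldman, \emph{Crooked planes}, Electron. Res. Announc. Amer. Math. Soc. \textbf{1} (1995), 10--17.

\bibitem{DG2} T. Drumm and W. Goldman, \emph{The geometry of crooked planes}, Topology \textbf{38} (1999), 323--351.

\bibitem{FG} D. Fried and W. Goldman, \emph{Three-dimensional affine crystallographic groups}, Adv. Math. \textbf{47} (1983), 1--49.

\bibitem{GLM} W. Goldman, F. Labourie and G. Margulis, \emph{Proper affine actions and geodesic flows of hyperbolic surfaces}, Ann. of Math. \textbf{170} (2009), 1051--1083.

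\bibitem{GL} W. Goldman and G. Laun, \emph{Affine Coxeter extensions of the two-holed projective plane}, arXiv:1511.05228.

\bibitem{Ka} S. Kakutani, \emph{A generalization of Brouwer's fixed point theorem}, Duke Math. J. \textbf{8} (1941), 457--459.

\bibitem{Ma} G. Margulis, \emph{Complete affine locally flat manifolds with a free fundamental group}, J. Soviet Math. \textbf{36} (1987), 129--139.

\bibitem{Pa} P. Panda, \emph{Parametrisation of decorated Margulis spacetimes using strip deformations}, arXiv:2306.09985.

\bibitem{Pe} R. Penner, \emph{The decorated Teichm\"uller space of punctured surfaces}, Comm. Math. Phys. \textbf{113} (1987), 299--339.

\bibitem{RSS} G. Rote, F. Santos and I. Streinu, \emph{Expansive motions and the polytope of pointed pseudo-triangulations}, in Discrete and Computational Geometry, Algorithms Combin. \textbf{25}, Springer, 2003, 699--736.

\end{thebibliography}

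\end{document}
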